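# Optimal work for Write-All against an adaptive adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Write-All problem, $p$ unreliable processors must perform $n$ tasks, coordinating through shared memory. The lower bound $\Omega(n+p\log p)$ on total work dates from the early 1990s. We match it, deterministically, for synchronous processors that crash and restart, and for asynchronous processors with compare-and-swap. With asynchronous read/write registers we obtain $O(n+p\log p\log\log p)$. For $p=n$, the previous bounds in that model were $O(n\log^3 n)$ randomized and $O(n\log^7 n)$ deterministic.

## 1. Introduction

There are $n$ tasks and $p$ numbered processors, with $4\le p\le n$. A task takes one step and may be performed repeatedly. Shared memory consists of initially empty $O(\log n)$-bit registers. A processor may halt only after all tasks have been performed, and it must halt if it keeps taking steps. The *work* is the total number of steps. The adversary sees the entire state.

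Kanellakis and Shvartsman [KS] introduced this problem, which underlies simulations of parallel algorithms on faulty machines. We consider three models.

- **(S) Synchronous crashes and restarts.** In each cycle, every live processor makes $O(1)$ reads followed by $O(1)$ writes. Write conflicts are resolved arbitrarily. The adversary may crash a processor at any point and restart it in a later cycle with its private memory erased. Work counts completed cycles, as in [BKRS].
- **(C)** Asynchronous processors with reads, writes and compare-and-swap.
- **(R)** Asynchronous processors with reads and writes only.

### Previous results

Lower bounds of the form $\Omega(n+p\log p)$ appear in [KPRS, BKRS, MS]. The best upper bounds we know are as follows.

- For synchronous crashes without restarts and $p=n$, the bound is $O(n\log^2 n/\log\log n)$ [KS, KPRS]; see also [GRS].
- With $f$ crashes and restarts, [BKRS] gives $O(\min\{n+p\log^2 n+f\log n,\ np^{0.6}\})$.
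- In model (R), improving on [AW, CK], Alistarh, Bender, Gilbert and Guerraoui [ABGG] obtained $O(n+p\log p\log^2 n)$ with randomization. They also gave a nonconstructive deterministic algorithm with work $O(n+p\log^7 n)$.

Martel and Subramonian [MS] achieve optimal expected work against an oblivious adversary. Fischer and Gelles [FG] recently completed $n$ tasks in $O(\log n)$ rounds of a congested clique in which a constant fraction of the nodes crash. There, every node can hear from all others in each round.

### New results

**Theorem 1.** There are deterministic Write-All algorithms with worst-case work

1. $O(n+p\log p)$ in model (C);
2. $O(n+p\log p)$ in model (S), for any number of crashes and restarts;
3. $O(n+p\log p\log\log p)$ in model (R).

The first two bounds are optimal, the second even without restarts. In model (R), a factor $\log\log p$ remains open.

The algorithms use fixed tables of size polynomial in $p$, whose existence we prove probabilistically. In this sense they are nonconstructive, like the deterministic algorithm of [ABGG]. They use $O(p\log^2p)$ auxiliary registers in (C) and (S), and $p^2\operatorname{polylog}p$ in (R). We do not optimize constants.

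### Approach

Kaplan, Sapir and Stemmer [KSS] study balls that are rethrown whenever an adaptive adversary deletes their bin. They view the throws as rejection sampling from a fixed random sequence, and take a union bound over all possible sets of surviving bins. This gives linear cost each time the number of bins halves.

We apply their idea with processors as balls and unfinished jobs as bins (Lemma 6). Fixed random schedules also appear in [AW, ABGG].

The obstacle is that rejected samples are free in [KSS] but cost work here. We must therefore keep the unfinished jobs dense in the array being sampled, while the adversary stalls the processors that maintain the array. Sections 3–5 give a program that does this and tolerates a small constant fraction of faults in every round. Sections 6–7 schedule it by rejection sampling.

## 2. Tools

Write $[m]=\{0,\dots,m-1\}$. Logarithms are binary.

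**Expanders.** For every $\lambda>0$ and every $m$, there is a regular multigraph on $[m]$, of degree depending only on $\lambda$, whose nontrivial normalized eigenvalues have absolute value at most $\lambda$ (see [HLW]). Let $f_S(g)$ be the fraction of edges at $g$ that end in $S$. Then

$$\sum_g\bigl(f_S(g)-|S|/m\bigr)^2\le\lambda^2|S|.\tag{1}$$

By Cauchy–Schwarz, $S$ has at least $|S|/(|S|/m+\lambda^2)$ neighbours.

**Lemma 2.** For every integer $\Delta\ge1$ and $0<\delta<1/4$ there are $d$ and $\mu>0$ with the following property. For every $w$, each of $2\Delta^2w$ *requests* can be given a list of $d$ *candidates*, from a given set of size at least $w/2$, so that in every set $Q$ of at most $\mu w$ requests, all but $4\delta|Q|$ have at least 32 candidates occurring exactly once in the lists of $Q$.

*Proof.* Take $d\ge\max(64,2/\delta)$ and choose all entries independently and uniformly. For $k\le\mu w$ with $\mu$ small, the probability that some $k$ lists contain fewer than $(1-\delta)dk$ distinct entries is at most

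$$(2e\Delta^2w/k)^k\,2^{dk}\,(2dk/w)^{2k}\le4^{-k}.$$

These bounds sum to less than 1, so we can fix lists for which this never happens. Then at most $2\delta d|Q|$ entries in the lists of $Q$ are not unique. Hence at most $4\delta|Q|$ lists have fewer than $d/2$ unique entries. ∎

**Locks.** We use Lamport's one-shot lock [L], which has two registers $X$ and $Y$. A contender writes its name to $X$, reads $Y$, and loses if $Y$ is set. Otherwise it sets $Y$, and wins if it then reads its own name in $X$. At most one attempt wins, and a first attempt that overlaps no other attempt wins. Both facts also hold for *write-once* registers, which ignore every write after the first.

## 3. The gate program

A *gate* is a short sequential procedure. A gate program has rounds $1,\dots,R$, with $m_r$ gates in round $r$. An execution is **$\varepsilon$-orderly** if each gate runs at most once, possibly only in part, and there are times $0=T_0<T_1<\dots<T_R$ such that:

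- **(O1)** All but $\varepsilon m_r$ gates of round $r$ are *timely*: they run from start to finish within $(T_{r-1},T_r]$.
- **(O2)** For $s\ge1$, at most $\varepsilon8^{-s}m_r$ gates of round $r+s$ take a step by time $T_r$.

We construct a program that performs all tasks in every $\varepsilon$-orderly execution, for an absolute constant $\varepsilon$. Its registers may be all ordinary or all write-once.

### Nodes and items

The parameters are $W=2^L$ and an integer $0\le h\le L$. For $0\le t\le L+1$, *layer* $V_t$ is a copy of $[w_t]$, where $w_t=W/2^{\min(t,h)}$. Its elements are *nodes*. Divide the tasks into $W$ blocks of size at most $b=\lceil n/W\rceil$, one for each node of $V_0$.

Take an expander on $[w_{t-1}]$ with $\lambda^2=1/128$, and let $d_0$ be its degree. A node $x\in V_{t-1}$ is *watched* by the nodes $g\bmod w_t$ of $V_t$, where $g$ ranges over the neighbours of $x$. Each node has at most $d_0$ watchers and watches at most $2d_0$ nodes. Moreover,

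$$S\subseteq V_{t-1},\ |S|\le w_{t-1}/128\quad\Longrightarrow\quad S\text{ has at least }32|S|\text{ watchers}.\tag{2}$$

Let $\Sigma_t=\{0\}$ for $t\le h$ and $\Sigma_t=\{0,1\}$ for $t>h$. Then

$$|\Sigma_t|\,w_{t-1}=2w_t.\tag{3}$$

For $t\le L$, a *$t$-item* is a string $x\ell$ with *base* $x\in V_s$, $s\le t$, and *label* $\ell\in\Sigma_{s+1}\times\dots\times\Sigma_t$. A node of $V_t$ is a $t$-item with empty label. The *prefixes* of $x\ell$ are the items $x\ell'$ with $\ell'$ a prefix of $\ell$, including $x\ell$ itself.

Models (C) and (S) use $h=L$, so labels carry no information there. Model (R) needs many more gates per round than processors. There we stop halving the layers at width $\Theta(p)$ and double the items instead.

Each node $y$ outside $V_0$ has a lock, a register $\mathrm{ptr}(y)$, and bits $\mathrm{closed}(y)$ and $\mathrm{void}(y)$. A node $y\in V_s$ *holds* the following $(s-1)$-items:

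- the nodes that it watches;
- the item in $\mathrm{ptr}(y)$, if there is one and $\mathrm{void}(y)$ is unset.

The *children* of $y\ell$ are the items $\alpha\sigma\ell$, where $y$ holds $\alpha$ and $\sigma\in\Sigma_s$. The children of a $t$-item are $t$-items. Over the whole execution an item has at most $\Delta=2(2d_0+1)$ children, since $\mathrm{ptr}(y)$ will be written at most once.

### The ledger

Progress is recorded by two operations. The operation $\mathrm{mark}(\beta)$ succeeds or fails, and $\mathrm{find}(\beta)$ returns true or false. An item is **pending** until a mark on one of its prefixes has returned success.

A $t$-item $x\ell$ becomes **blocked** when, for some $s\ge1$, mark is invoked on a $(t+s)$-item $x\ell'$ whose label agrees with $\ell$ in the first $\max(0,|\ell|-2s)$ letters. One such invocation blocks at most $4^s$ of the $t$-items.

Section 5 implements the operations with these guarantees.

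- **(L1)** $\mathrm{find}(\beta)$ returns true only if mark has been invoked on a prefix of $\beta$.
- **(L2)** If $\beta$ is not pending when $\mathrm{find}(\beta)$ begins, the call returns true.
- **(L3)** $\mathrm{mark}(\beta)$ fails only if $\beta$ is blocked by the time the call returns.

### The gates

*Epoch* $t$, for $0\le t\le L$, consists of a round of gates $A_t(v)$ followed by a round of gates $B_t(v)$, for $v\in V_t$.

**Gate $A_t(v)$** calls Handle$(v,2)$.

**Handle$(\beta,k)$**, where $\beta$ has base $y$:

1. If $\mathrm{find}(\beta)$ is true, go to step 4.
2. If $k=0$, go to step 5.
3. If $y\in V_0$, perform its block. Otherwise set $\mathrm{closed}(y)$, then read $\mathrm{ptr}(y)$ and $\mathrm{void}(y)$ to list the children of $\beta$. Call Handle$(\cdot,k-1)$ on each child. If any call fails, go to step 5.
4. Call $\mathrm{mark}(\beta)$. If it succeeds, return success.
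5. If $k=2$, stop. Otherwise return the outcome of Place$(\beta)$.

Each position below the root of this recursion is a *request*, with a globally unique name. There are at most $2\Delta^2$ per gate. Lemma 2 assigns candidates in $V_{t+1}$ to the requests of epoch $t$.

**Place$(\beta)$**, issued by request $q$:

1. Attempt the locks of all candidates of $q$. Fail if fewer than 32 are won.
2. Let $Y$ consist of 32 of the nodes won. Write $\beta$ to $\mathrm{ptr}(y)$ for each $y\in Y$. Then read their closed bits, and fail if any is set.
3. Write $q$ to a register $\mathrm{claim}(\beta)$. From this moment $\beta$ is **placed**. Then write $(\beta,Y)$ to a register $\mathrm{rec}(q)$ and return success.

**Gate $B_t(v)$** removes duplicates. For each request $q$ of $A_t(v)$ it reads $\mathrm{rec}(q)$. If it finds $(\beta,Y)$, it reads $\mathrm{claim}(\beta)$. If that value is not $q$, it sets $\mathrm{void}(y)$ for all $y\in Y$.

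Each gate takes $O(b)$ steps plus $O(1)$ ledger operations.

## 4. Analysis of the gate program

The first lemma shows that pending items have many pending holders. This will force most pending items to be held directly by the newest layer.

**Lemma 3.** Fix a moment in an execution. Let $\beta$ be a pending, unplaced $t$-item with base below layer $t$. Then $\beta=\alpha\sigma\ell$, where $\alpha$ is an $(s-1)$-item, $s\le t$ and $\sigma\in\Sigma_s$, and there is a set $Y\subseteq V_s$ such that $y\ell$ is pending for all $y\in Y$ and one of the following holds:

- (i) $\alpha$ is a node and $Y$ is its set of watchers;
- (ii) $|Y|=32$, and every $y\in Y$ has $\mathrm{ptr}(y)=\alpha$ and $\mathrm{void}(y)$ unset.

*Proof.* Let $\alpha$ be the longest prefix of $\beta$ that is either its base or placed. It is a proper prefix. If $\alpha$ is the base, let $Y$ be its watchers.

Otherwise let $q$ be the request currently named in $\mathrm{claim}(\alpha)$, and let $Y$ be its 32 nodes. The request wrote this register only once, so the register has contained $q$ ever since. The gate that can void these nodes reads the claim only after $\mathrm{rec}(q)$ is written. Hence it has not voided them, and (ii) holds.

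In both cases, every listing of children made so far at a node $y\in Y$ found that $y$ holds $\alpha$. This is clear in case (i). In case (ii), $q$ wrote $\mathrm{ptr}(y)$ and then saw $\mathrm{closed}(y)$ unset, whereas a listing sets that bit before reading the pointer.

Suppose some $y\ell$ is not pending. Consider the first invocation of mark on any prefix of $y\ell$, say on $y\ell'$. By (L1), the find in step 1 of that call to Handle returned false. So Handle succeeded on every listed child of $y\ell'$, including $\alpha\sigma\ell'$. This prefix of $\beta$ was therefore successfully marked or placed. The first possibility contradicts that $\beta$ is pending, and the second contradicts the choice of $\alpha$. ∎

Fix the constants in the following order. Put

$$c=2\Delta^2(2d_0+193),\qquad \delta=\frac1{8(\Delta+1)c}.$$

Take $d,\mu$ from Lemma 2, and put $\rho=\min(1/128,\mu/c)$. Finally, take $\varepsilon\le1/2$ sufficiently small compared with $\rho$. In this section, the constants in $O(\cdot)$ depend only on $d_0$.

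Consider an $\varepsilon$-orderly execution. Let $\tau_t$ be the time $T_r$ for the second round of epoch $t$. Define:

- $Z_t$: the $t$-items pending at $\tau_t$;
- $F_t$: the nodes of $V_{t+1}$ whose pointer is written at some time in the execution and whose void bit is unset at $\tau_t$.

**Lemma 4.** For $0\le t\le L$, we have $|Z_t|\le\rho w_t$ and $|F_t|\le96\rho w_t$.

*Proof.* We use induction on $t$. Write $w=w_t$. Each of the following quantities is $O(\varepsilon w)$:

- The number of untimely gates in epochs $t-1$ and $t$, by (O1).
- The number of nodes of $V_{t+1}$ closed by $\tau_t$. Only gates of later epochs close them, so (O2) applies.
- The number of $t$-items blocked by $\tau_t$. By (O2), it is $O(\sum_{s\ge1}4^s\varepsilon8^{-s}w)$.

Below, "blocked" means blocked by $\tau_t$.

For $t=0$, a timely gate successfully marks its node unless that node is blocked, and $F_0$ is empty. This proves the base case.

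Let $t\ge1$. Let $U$ be the set of $t$-items with base below layer $t$ that are pending at $\tau_{t-1}$. By induction and (3),

$$|U|\le2\rho w,\qquad |F_{t-1}|\le192\rho w.$$

*Few requests are issued.* Let $Q$ be the set of requests of epoch $t$ that ever call Place. Suppose $A_t(v)$ is timely, $v\notin F_{t-1}$, and no child of $v$ arising from a watched node is blocked or in $U$. By (L2) and (L3), every child of $v$ is found and successfully marked, so the gate never calls Place. Consequently

$$|Q|\le2\Delta^2\bigl(d_0|U|+|F_{t-1}|+O(\varepsilon w)\bigr)\le c\rho w\le\mu w.$$

*Few requests fail.* By Lemma 2, at most $4\delta|Q|$ requests fail in step 1 of Place. A request of a timely gate that fails in step 2 has won a node closed by $\tau_t$. Each node has at most one winner, so there are $O(\varepsilon w)$ such requests.

Call $v\in V_t$ *bad* if $A_t(v)$ is untimely or one of its calls to Place fails. There are at most $4\delta c\rho w+O(\varepsilon w)$ bad nodes. If $v$ is not bad, its gate invokes mark on $v$ and on every listed child of $v$. Each of these items is then blocked or no longer pending at $\tau_t$.

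*Bounding $Z_t$.* A $t$-item placed by $\tau_{t-1}$ was placed by an untimely gate, so there are $O(\varepsilon w)$ of them. Apply Lemma 3 at time $\tau_{t-1}$ to every other $\beta\in U$.

First consider the items with $s<t$. For these, all the items $y\ell$ lie in $U$.

- In case (ii), the item $y\ell$ determines $\beta$ up to the letter $\sigma$. So this case covers at most $2|U|/32$ items.
- In case (i), fix $s,\sigma,\ell$ and let $S$ be the set of corresponding bases. These are bases of distinct members of $Z_{t-1}$, so $|S|\le\rho w_{t-1}\le w_{s-1}/128$. By (2), they yield at least $32|S|$ items $y\ell\in U$. Each such item is counted for at most two triples $(s,\sigma,\ell)$. So this case also covers at most $2|U|/32$ items.

Together these cases cover at most $|U|/8\le\rho w/4$ items.

For each item $\beta$ with $s=t$, choose one $y\in Y$. In case (ii), only an untimely gate of epoch $t-1$ can void $y$ after $\tau_{t-1}$, and this affects $O(\varepsilon w)$ items. Apart from those items, $A_t(y)$ lists $\beta$ as a child whenever it is timely. Here we use that its initial find is false by (L1), since no other call marks the item $y$. So $\beta$ stays pending only if it is blocked or $y$ is bad.

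The remaining members of $Z_t$ are bad or blocked nodes of $V_t$. Therefore

$$|Z_t|\le\frac{\rho w}4+(\Delta+1)\,4\delta c\rho w+O(\varepsilon w)=\frac34\rho w+O(\varepsilon w)\le\rho w.$$

*Bounding $F_t$.* A request writes at most 32 pointers. Set aside the $O(\varepsilon w)$ requests whose $A$-gate or $B$-gate is untimely, or that fail in step 2 of Place.

Any other request contributing to $F_t$ placed an item that is blocked or in $U$, by (L2) and (L3). Its $B$-gate read the request's own name in the claim register. During the time window of the $B$-round, claim registers of $t$-items change only through writes by untimely gates. Thus there is at most one such request per item, plus $O(\varepsilon w)$ more in total. Hence

$$|F_t|\le32|U|+O(\varepsilon w)\le96\rho w.\qquad∎$$

**Corollary 5.** In an $\varepsilon$-orderly execution, all tasks are performed by $\tau_L$.

*Proof.* By (L1), the first invocation of mark on an item with base $x\in V_0$ comes after the block of $x$ has been performed. An unfinished block would therefore leave all of its $2^{L-h}=w_L$ distinct $L$-items pending. This contradicts Lemma 4. ∎

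## 5. Implementing the ledger

### Write-once registers, with $h=L$

Keep one register per base. To mark a $t$-item, write $t$ to that register, read it, and succeed if the value is at most $t$. To find a $t$-item, return whether the register contains a value at most $t$.

There is only one label of each length, so (L1)–(L3) are immediate. Both operations take $O(1)$ steps.

### Ordinary registers, with any $h$

We use binary search on prefix lengths, as in [WVTP], and add warning bits to handle concurrency.

Fix a base. Let $H=\lceil\log(L+1)\rceil$. Write $\ell|k$ for the first $\max(k,0)$ letters of $\ell$. Each label has two bits, $\mathrm{mk}[\ell]$ and $\mathrm{via}[\ell]$. The *truncations* of an integer $j$ are the numbers $2^i\lfloor j/2^i\rfloor$ for $0\le i\le H$.

**find$(\ell)$.** Set $k=0$. For $i=H-1,\dots,0$, let $k'=k+2^i$, and set $k=k'$ if $k'\le|\ell|$ and $\mathrm{via}[\ell|k']$ is set. After each assignment to $k$, including the first, read $\mathrm{mk}[\ell|k]$. If it is set, return true, *with length $k$*. If the loop ends, return false.

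**mark$(\ell)$**, with $j=|\ell|$:

1. For $0\le i\le H$, put $u=\lfloor j/2^i\rfloor$ and set the warning bit indexed by $(i,u,\ell|(u-3)2^i)$.
2. Run find$(\ell)$. Let $k$ be the length returned, or $j$ if the result is false.
3. For each truncation $m$ of $j$, first set $\mathrm{mk}[\ell|m]$ if $m\ge k$. Then set $\mathrm{via}[\ell|m]$ in either case.
4. For $0\le i\le H$, read the warning bits $(i,u,\ell|(u-3)2^i)$ with $u-\lfloor j/2^i\rfloor\in\{2,3\}$. For $i=0$, also include $u=j+1$. Succeed if all these bits are unset.

Both operations take $O(H)$ steps.

**Proof of (L1).** By induction on time, $\mathrm{mk}[\ell]$ is set only if mark has been invoked on a prefix of $\ell$.

**Proof of (L3).** Suppose step 4 sees a warning at scale $i$, set by a mark on a label $\ell'$ of length $j+s$. The allowed values of $u$ give $s\ge2^i$ and

$$(u-3)2^i\ge j-2^{i+1}\ge j-2s.$$

So $\ell$ and $\ell'$ agree in the first $\max(0,j-2s)$ letters, and $\ell$ is blocked.

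**Proof of (L2).** Suppose mark$(\ell)$ succeeds. Let $j=|\ell|$, and let $\theta$ be the time its step 3 ends.

Every mark on a proper extension $\ell'$ sets, in step 1, a warning that mark$(\ell)$ reads. To see this, take the least $i$ with $\lfloor|\ell'|/2^i\rfloor-\lfloor j/2^i\rfloor\le3$. This difference is at least 1 if $i=0$, and at least 2 otherwise. The warning was seen unset, so every such mark begins step 2 after $\theta$.

We prove the following invariant:

> **(I)** On every proper extension of $\ell$, if via is set then mk is set.

Consider find$(\ell')$, where $\ell'$ extends or equals $\ell$, starting after $\theta$ and running while (I) holds. Until it returns, its variable $k$ follows the binary expansion of $j$:

- If bit $i$ of $j$ is 1, then $k'$ is a truncation of $j$, so the search moves to $k'$.
- If bit $i$ is 0, then $k'>j$. The search either stays put, or moves to $k'$ and returns true by (I).

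If it does not return earlier, it reaches $k=j$ and finds $\mathrm{mk}[\ell]$ set. So it returns true.

The returned length $k$ is either at most $j$, or a multiple of some $2^i$ with $k-2^i\le j<k\le|\ell'|$. In both cases, every truncation of $|\ell'|$ exceeding $j$ is at least $k$. Indeed, in the second case, truncations at scales up to $i$ are at least $k$, and the others are multiples of $2^i$.

Thus step 3 of a mark on a proper extension preserves (I). No other operation writes the bits in (I). So (I) always holds, and (L2) follows. ∎

## 6. Scheduling by rejection sampling

Append rounds of empty gates to the program, halving the width each time, until $m_R=1$. Then $m_{r+1}\in\{m_r,m_r/2\}$ throughout.

Put $\gamma=\varepsilon/8$ and $\eta=\gamma/40$. Give each round an expander on $[m_r]$ with $\lambda^2=\eta\gamma^2$, and give each gate a *done* bit.

Let $x_r$ be the fraction of gates in round $r$ that are not done. Let $\mathrm{miss}_r(g)$ be the corresponding fraction among the neighbours of $g$. By (1), at any moment

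$$|\mathrm{miss}_r(g)-x_r|<\gamma\quad\text{for all but }\eta m_r\text{ values of }g.\tag{4}$$

Both fractions only decrease. A value of miss obtained by reading the bits one at a time therefore lies between its true values at the start and end of the reading.

Each processor has, for each round $r$, a fixed *tape* of entries from $[m_r]$. It starts at round 1 and repeats the following **visit**, in which $r$ is its current round.

1. Take the next unused entry $g$ of its tape for round $r$.
2. If $r=1$ or it observes $\mathrm{miss}_{r-1}(g)\le4\gamma$, then gate $g$ is *admitted*. In that case, serve the gate and then set its done bit.
3. If it observes $\mathrm{miss}_r(g)\le2\gamma$, *advance* to round $r+1$, halting if $r=R$. Otherwise *retreat* to round $\max(1,r-1)$.

Section 7 defines serving. The present section does not depend on that definition.

The next lemma is the union bound of [KSS], extended to cover how far each processor has read its tape.

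**Lemma 6.** There is a constant $C\ge1$ such that, with $K_r=C(m_r+p)$, independent uniform tapes for round $r$ have the following property with probability at least $1-e^{-p}$. For every $S\subseteq[m_r]$ and every choice of prefixes of the $p$ tapes, of total length $N$, the number of their entries in $S$ differs from $N|S|/m_r$ by at most $\eta N+K_r$.

*Proof.* For a single choice, Hoeffding's inequality bounds the failure probability by $2\exp(-2\eta^2N-4\eta K_r)$. Summing over all sets and prefix lengths gives

$$2^{m_r+1}(1-e^{-2\eta^2})^{-p}e^{-4\eta K_r},$$

which is at most $e^{-p}$ for large $C$. ∎

Fix tapes with this property for every round.

**Lemma 7.** In every execution, round $r$ receives $O(m_r+p)$ visits.

*Proof.* Consider any finite execution. Let $N_r$ count the visits to round $r$, and let $D_r$ count those that end in a retreat.

Let $\theta_1$ be the first time that $x_{r-1}\le3\gamma$, with $\theta_1=0$ if $r=1$. Let $\theta_2$ be the first time that $x_r\le\gamma$. A time that never occurs is taken to be just after the end of the execution. We classify retreats by when their visit starts.

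*Before $\theta_1$.* Each such visit is preceded by a distinct advance from round $r-1$, made while $x_{r-1}>3\gamma$. By (4) and monotonicity, the entries causing these advances all lie in one set of density at most $\eta$. Lemma 6 bounds their number by $2\eta N_{r-1}+K_{r-1}$.

*At or after $\theta_2$.* The entries causing these retreats also lie in one set of density at most $\eta$. There are at most $2\eta N_r+K_r$ of them.

*In $[\theta_1,\theta_2)$.* Suppose $J$ visits start in this interval. Let $S$ consist of the gates that satisfy the admission condition at $\theta_1$ and are not done just before $\theta_2$. By (4),

$$|S|\ge(\gamma-2\eta)m_r\ge\gamma m_r/2.$$

Any of these $J$ visits that draws an entry of $S$ is still unfinished just before $\theta_2$. So at most $p$ of them do. The $J$ entries form the difference of two families of tape prefixes, and Lemma 6 gives

$$\gamma J/2-2(\eta N_r+K_r)\le p.$$

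Let $M=\max_rN_r/K_r$. Since $K_{r-1}\le2K_r$, the three bounds give

$$D_r\le(10\eta/\gamma)MK_r+O(K_r)=MK_r/4+O(K_r).$$

At most $D_{r+1}+p$ visits advance from round $r$, where $D_{R+1}=0$. At most $p$ visits are unfinished. Hence

$$N_r\le D_r+D_{r+1}+2p\le MK_r/2+O(K_r).$$

Maximizing over $r$ gives $M=O(1)$. ∎

**Lemma 8.** Suppose some processor halts. Let $T_r$ be the first time that $x_r\le5\gamma$. Then $T_1<\dots<T_R$ all precede the first halt. For $s\ge1$, at most $8\eta\,8^{-s}m_r$ gates of round $r+s$ are admitted by $T_r$.

*Proof.* A processor halts only after the single gate of round $R$ is done, so $T_R$ precedes the halt.

By (4), at most $\eta m_r\le m_{r+1}/4$ gates of round $r+1$ are admitted while $x_r>5\gamma$. Only admitted gates become done. So if $T_{r+1}$ exists, then $T_r$ exists and is earlier. This also proves the case $s=1$.

Let $S_s$ be the set of gates of round $r+s$ admitted by $T_r$, and suppose it has density at most $1/4$. Each member of $S_{s+1}$ has at least a fraction $1-4\gamma\ge3/4$ of its neighbours in $S_s$. By (1),

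$$|S_{s+1}|\le4\lambda^2|S_s|\le|S_s|/8.$$

In particular, $S_{s+1}$ also has density at most $1/4$, and the induction continues. ∎

Since $8\eta\le\varepsilon$, this gives (O2). It also shows that

$$\text{all but }(5\gamma+2\eta)m_r\text{ gates of round }r\text{ are first admitted after }T_{r-1}\text{ and done by }T_r.\tag{5}$$

## 7. Proof of Theorem 1

### Model (C)

Let $W$ be the least power of two that is at least $p\log p$, and let $h=L$. Compare-and-swap implements write-once registers.

Processors share a single run of each gate by logging its reads, as in [BBW]. To serve a gate, a processor executes its code from the beginning. At the gate's $i$-th read, it reads the register and offers the result to the gate's $i$-th write-once log entry, using a special symbol for "empty". It then reads that entry and continues with the logged value.

All processors serving the gate therefore follow the same sequence of steps. Assign to each logical read the time of the physical read whose result was logged. Assign to each write or task step the time of its first execution. Repeated writes have no effect.

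These times are increasing, because a processor starts a step only after the preceding logical step has taken effect. So each gate runs once, starting after its first admission and finishing before its done bit is set.

By Lemma 8 and (5), the execution up to the first halt is $\varepsilon$-orderly. By Corollary 5, all tasks have then been performed. By Lemma 7, the total number of visits is

$$O\Bigl(\sum_r(m_r+p)\Bigr)=O(W+pL)=O(p\log p).$$

Each visit costs $O(b)$, so the work is $O(n+p\log p)$. In particular, every processor that keeps taking steps halts. The claim registers dominate the memory, and there are $O(WL)$ of them.

### Model (S)

The preceding algorithm shares only write-once registers. We simulate one of its steps per cycle.

To write a register, read it and write only if it is empty. A cycle is then equivalent to performing all reads, then the winning writes, then the losing writes, which have no effect.

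Each processor keeps its $O(1)$-word state and its tape positions in shared memory. It commits a step by writing the new state to the idle one of two buffers and then flipping a pointer. It updates a tape position by reading it in one step and writing the new value in another. Repeating an uncommitted step is harmless.

Thus a crash followed by a restart acts as a delay, and each completed cycle commits one step. The first processor to finish raises a flag, which everyone reads in each cycle and which ends the computation. The bound for (C) applies.

### Model (R)

Let $\kappa>0$ be a small constant, chosen below. Let $W$ be the least power of two that is at least $(p\log p)/\kappa$. Choose $h$ so that $p/\kappa\le w_h<2p/\kappa$.

Give every gate a lock. To serve a gate, a processor attempts its lock and runs the gate if it wins. Each gate then runs at most once.

Call a gate *contested* if two visits to it overlap in time. An uncontested gate that is done ran to completion before its done bit was set.

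**Lemma 9.** If $\kappa$ is small enough, the tapes can be chosen so that, in every execution, each round of width $m\ge p/\kappa$ has fewer than $\gamma m$ contested gates.

*Proof.* By Lemma 7, such a round receives at most $C_1m$ visits, for an integer constant $C_1$ independent of $\kappa$.

Suppose $k=\lceil\gamma m\rceil$ gates are contested. For each, choose two overlapping visits and a moment in their overlap. This gives $k$ disjoint pairs of tape positions, with equal entries in each pair. The positions lie in prefixes of total length $C_1m$. The chosen moments order the pairs consistently with the order on every tape.

We count such patterns of positions. Writing the prefixes consecutively with separators shows that there are at most $3^{(C_1+1)m}$ choices of the selected positions.

Given the positions, there are at most $(4p)^k$ consistent pairings. To see this, encode a pairing by the following procedure.

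> **Match$(i)$.** Consider the first remaining selected position on tape $i$. Output the tape $j$ containing its partner. While that partner is not the first remaining selected position on tape $j$, output 1 and call Match$(j)$. Then output 0 and delete the pair.

Repeatedly call Match on the first tape with a remaining selected position. A recursive call concerns a strictly earlier pair, so the procedure terminates and handles each pair exactly once. It outputs $k$ tape names and at most $2k$ bits. Replaying it from this output recovers the pairing.

For random tapes, a given pattern has equal entries in all its pairs with probability $m^{-k}$. The probability that any pattern does is at most

$$3^{(C_1+1)m}(4\kappa)^{\gamma m}\le e^{-m}$$

when $\kappa$ is small. Since $e^{-m}+e^{-p}<1$, each round has tapes that contain no such pattern and also satisfy Lemma 6. ∎

The appended empty rounds are irrelevant to Corollary 5. In each other round, (5) and Lemma 9 leave at most $(6\gamma+2\eta)m_r\le\varepsilon m_r$ untimely gates. So the execution is $\varepsilon$-orderly, and all tasks are performed before any processor halts.

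There are again $O(W+pL)=O(p\log p)$ visits. With the second ledger of Section 5, each costs $O(b+\log\log p)$. The work is therefore $O(n+p\log p\log\log p)$. There are $p^2\operatorname{polylog}p$ items, which gives the memory bound.

### Optimality

For completeness, we prove the known lower bound for deterministic algorithms in exactly these models.

Run all processors in lockstep without failures. In the asynchronous models, order the steps of each time slot as follows:

1. reads, and compare-and-swaps that would not change the value their register had at the start of the slot;
2. the other compare-and-swaps;
3. all remaining steps.

At most one compare-and-swap then changes each register in a slot.

Say that a step *depends on* the previous step of its processor, on the steps that wrote the values it reads, and transitively on their dependencies. A step in slot $k$ depends on $2^{O(k)}$ steps.

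Fix a halting step, and keep only that step and those it depends on. This amounts to crashing or delaying each other processor at some point. Every remaining step reads the same values as before, so the chosen processor still halts. The remaining steps must therefore include all $n$ tasks.

It follows that every processor takes $\Omega(\log n)$ steps in the original execution. Its work is $\Omega(n+p\log n)$, and hence $\Omega(n+p\log p)$. This completes the proof of Theorem 1. ∎
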